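# Periodic points and separable deformations of finite linear groups

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. General notation. 3. Divided differences. 4. Periodic points. 5. Gelfand–Graev modules. 6. Deformation. 7. Appendix: a uniqueness lemma.

## 1. Introduction

The algebra of a finite group over an algebraically closed field $k$ is a product of matrix algebras when the characteristic does not divide the order of the group (Maschke's theorem). Donald and Flanigan [DF] conjectured in 1974 that, in every characteristic, it is the special fibre of a flat algebra over $k[[t]]$ whose generic fibre is separable. We prove this for the groups $\mathrm{GL}_n(q)$, for all $n$ and $q$, in every characteristic $\ell$ not dividing $q$. The generic fibre has the same matrix factors as the complex group algebra. The same holds for $\mathrm{SL}_n(q)$ and $\mathrm{PSL}_n(q)$ when $\ell\nmid q(q-1)$ (Theorem C and Corollary 6.2).

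The conjecture is known for abelian groups [DF], for cyclic or dihedral Sylow subgroups [Sc, ES], for normal abelian Sylow subgroups [GS1] and for the quaternion group of order 8 [BG]. Hecke algebras give it for symmetric groups and finite reflection groups [GS2, GGS]. The blocks of $\mathrm{GL}_n(q)$ with abelian defect groups are related to blocks with normal defect groups by derived equivalences [CR]. We make no assumption on defect groups.

There are two difficulties. First, $q$ cannot serve as the parameter of the deformation, since the dimension of the algebra depends on it. Second, the $q$-Schur algebras, which do have such a parameter, account only for quotients of the blocks [DJ, T, BDK].

We vary the polynomial $x^q$ instead of the integer $q$. To a monic polynomial $F$ of degree $q$ we attach an algebra $S_n(F)$, built from divided difference operators (§3). It is controlled by the periodic points of $F$. If no multiplier of a cycle is zero or a root of unity, it is semisimple, and this also proves that it is flat in families (§4).

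We then show that $k\mathrm{GL}_n(q)$ is Morita equivalent to a direct factor of $S_n(x^q)^{\mathrm{op}}$ (§5). It remains to deform $x^q$, in characteristic $\ell$, to a polynomial all of whose cycles are repelling (§6).

The main results are Theorems A, B and C. We do not settle the conjecture for arbitrary groups. In particular we treat neither the defining characteristic nor $\mathrm{SL}_n(q)$ when $\ell$ divides $q-1$.

For linear $F$, the operators of §3 are those of affine Schur algebras [MS]. Our bases follow Stroppel and Webster [SW], and the argument with poles follows Ginzburg, Kapranov and Vasserot [GKV]. We rely on the description of the endomorphisms of Gelfand–Graev modules due to Helm [He] and to Li and Shotton [LS]. The principle that modular representations of a finite reductive group are determined by the action of Frobenius on a Hecke category appears in the work of Eteve [E1], who also studies generic forms of the unipotent part [E2]. We use no result of these last two papers.

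## 2. General notation

### 2.1. Compositions

Compositions have positive parts. For a composition $\mu=(\mu_1,\dots,\mu_r)$ of $n$, let $\Pi(\mu)$ be the set of ordered partitions $X=(X_1,\dots,X_r)$ of $\{1,\dots,n\}$ with $|X_i|=\mu_i$. We write $X(a)=i$ if $a\in X_i$.

Let $\mathrm{Mat}(\mu,\nu)$ be the set of matrices of non-negative integers with row sums $\mu$ and column sums $\nu$. Reading the non-zero entries of $M$ row by row, or column by column, gives compositions $\mathrm{row}(M)$ and $\mathrm{col}(M)$. They refine $\mu$ and $\nu$ respectively.

The *position* of $(X,Y)\in\Pi(\mu)\times\Pi(\nu)$ is the matrix $M=(|X_i\cap Y_j|)$. Put
$$\mathrm{Inv}(X,Y)=\{(a,b)\mid X(a)<X(b),\ Y(a)\ge Y(b)\}.$$
Its cardinality depends only on $M$ and is denoted by $l(M)$.

**Lemma 2.1.** *Suppose that $X(a)<X(b)$ and $Y(a)<Y(b)$. Let $X'$ be obtained from $X$ by exchanging $a$ and $b$. Then $|\mathrm{Inv}(X',Y)|>|\mathrm{Inv}(X,Y)|$.*

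*Proof.* The pair $(b,a)$ is a new inversion. Write $[\,\cdot\,]\in\{0,1\}$ for the truth value. For a third element $c$, the number of inversions between $c$ and $\{a,b\}$ increases by
$$\begin{aligned}&\big([X(a)<X(c)]-[X(b)<X(c)]\big)\big([Y(c)\le Y(b)]-[Y(c)\le Y(a)]\big)\\ +\,&\big([X(c)<X(b)]-[X(c)<X(a)]\big)\big([Y(a)\le Y(c)]-[Y(b)\le Y(c)]\big).\end{aligned}$$
All four factors are non-negative. ∎

### 2.2. Symmetric polynomials

Let $R$ be an integral domain and let $F\in R[x]$ be monic of degree $q\ge2$. Put
$$\Lambda_n=R[x_1,\dots,x_n]^{\mathfrak S_n},\qquad P_\mu=\Lambda_{\mu_1}\otimes\dots\otimes\Lambda_{\mu_r}\supset\Lambda_n .$$
The elementary symmetric polynomials are $\sigma_1,\dots,\sigma_n$. For $f\in P_\mu$ and $X\in\Pi(\mu)$, we write $f(X)$ for $f$ evaluated on the sets of variables indexed by $X_1,\dots,X_r$.

Let $F^*$ be the substitution $x_i\mapsto F(x_i)$. Let $I_\mu$ be the ideal of $P_\mu$ generated by the elements $F^*f-f$, and put
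$$A_\mu=P_\mu/I_\mu=A_{\mu_1}\otimes\dots\otimes A_{\mu_r}.$$
We abbreviate $P_{\mathrm{row}(M)}$ and $A_{\mathrm{row}(M)}$ to $P_M$ and $A_M$. If $f\in P_M$ and $(X,Y)$ has position $M$, then $f(X,Y)$ denotes $f$ evaluated on the sets $X_i\cap Y_j$.

**Lemma 2.2.** *The $R$-module $A_n$ is free of rank $q^n$.*

*Proof.* Over $\mathbf Z$, the ring $\mathbf Z[x_1,\dots,x_n]$ is free over the polynomial ring generated by the $\sigma_i(x_1^q,\dots,x_n^q)$. The submodule $\Lambda_n$ is a graded direct summand, so it is graded free. Its rank is $q^n$.

The ideal $I_n$ is generated by the $F^*\sigma_i-\sigma_i$, whose terms of highest degree are the $\sigma_i(x_1^q,\dots,x_n^q)$. Hence the same homogeneous basis is a basis of $\Lambda_n$ over the polynomial ring $R[F^*\sigma_i-\sigma_i]_{1\le i\le n}$. ∎

## 3. Divided differences

### 3.1. Definition

Put
$$\kappa_{ab}=\frac{x_a-F(x_b)}{x_a-x_b}.$$
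The *split* $d_{a,b}:\Lambda_{a+b}\to P_{(a,b)}$ is the inclusion. The *merge* $m_{a,b}:P_{(a,b)}\to\Lambda_{a+b}$ is given by
$$m_{a,b}(f)=\sum_{X\in\Pi(a,b)}f(X)\prod_{i\in X_1,\ j\in X_2}\kappa_{ij}.$$
This is a polynomial, since it is the usual divided difference of $f\prod(x_i-F(x_j))$. Merges are associative and splits are coassociative. We call $d_{b,a}m_{a,b}$ a *crossing*.

Let $\mathcal T$ be the following $R$-linear category. Its objects are the compositions. Its morphisms $\mu\to\nu$ are the $\Lambda_n$-linear maps $P_\mu\to P_\nu$ generated by multiplications by elements of the rings $P_\alpha$, and by splits and merges applied to adjacent tensor factors. It is monoidal under concatenation. A *diagram* is a composite of generators.

### 3.2. Kernels

Every $\varphi\in\mathcal T(\mu,\nu)$ can be written
$$\varphi(f)(Y)=\sum_{X\in\Pi(\mu)}\varphi(X,Y)f(X)$$
with rational functions $\varphi(X,Y)$. They are unique, by the linear independence of field embeddings, and therefore $\mathfrak S_n$-equivariant.

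A *path* in a diagram is a choice of an ordered partition at each level. Two blocks are united at a merge, one block is cut in two at a split, and nothing changes at a multiplication. A merge of blocks $(Z,Z')$ *records* the pairs in $Z\times Z'$.

The kernel $\varphi(X,Y)$ of a diagram is a sum over the paths from $X$ to $Y$. The term of a path is the product of the $\kappa_{ab}$ over the recorded pairs, times the values of the multiplications. Every pair in $\mathrm{Inv}(X,Y)$ is recorded at least once, because only such a merge can end the relation "$a$ lies in an earlier block than $b$". Put
$$\kappa(X,Y)=\prod_{(a,b)\in\mathrm{Inv}(X,Y)}\kappa_{ab}.$$

**Lemma 3.1.** *Let $\varphi\in\mathcal T(\mu,\nu)$. Let $M$ have maximal $l(M)$ among the positions where the kernel of $\varphi$ is non-zero. Then there is $f\in P_M$ such that $\varphi(X,Y)=f(X,Y)\kappa(X,Y)$ in position $M$.*

*Proof.* Fix $(X,Y)$ in position $M$. By the description with paths, $\varphi(X,Y)/\kappa(X,Y)$ has a denominator which is a product of differences $x_a-x_b$. It is invariant under the stabiliser of $(X,Y)$. Since $q\geq2$, no $x_i-F(x_j)$ is divisible by such a difference. It is therefore enough to show that $\varphi(X,Y)$ has at most a simple pole along $x_a=x_b$, and none unless $(a,b)$ or $(b,a)$ is an inversion.

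Let $\mathcal V$ be the local ring of this divisor, and let $X'$ be obtained from $X$ by exchanging $a$ and $b$. Let $D$ be the $\mathcal V$-algebra of functions $\Pi(\mu)\to\mathcal V$ generated by $P_\mu$. Then
$$\sum_Z\varphi(Z,Y)g(Z)\in\mathcal V\qquad\text{for all } g\in D.$$
For each $Z\notin\{X,X'\}$ choose $f_Z\in P_\mu$ such that $f_Z(X)-f_Z(Z)$ is a unit of $\mathcal V$. The function $g=\prod_Z(f_Z-f_Z(Z))$ is supported on $\{X,X'\}$, and $g(X)$ is a unit. So $\varphi(X,Y)\in\mathcal V$ if $X'=X$ or if $\varphi(X',Y)=0$. By Lemma 2.1 and maximality, this covers the pairs which are not inversions.

If $X'\ne X$, let $u\in P_\mu$ be the sum of the variables of the block of index $X(a)$. Using $g\cdot(u-u(X'))$ in place of $g$ shows that $(x_a-x_b)\varphi(X,Y)\in\mathcal V$. ∎

### 3.3. Bases

For $M\in\mathrm{Mat}(\mu,\nu)$, let $d_M:\mu\to\mathrm{row}(M)$ be the iterated split. Consider a succession $y:\mathrm{row}(M)\to\nu$ of crossings and merges. A path in $yd_M$ is *straight* if each crossing exchanges its two blocks. We call $y$ *reduced* for $M$ if every straight path, from $X$ to $Y$ say, has the following properties:

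- the position of $(X,Y)$ is $M$, and the blocks at the level $\mathrm{row}(M)$ are the non-empty $X_i\cap Y_j$ in lexicographic order;
- each pair of $\mathrm{Inv}(X,Y)$ is recorded exactly once, and no other pair is recorded.

For example, pass from $\mathrm{row}(M)$ to $\mathrm{col}(M)$ by crossings in such a way that two blocks cross at most once, and then merge each column. This is reduced for $M$. We denote it by $y_M$.

**Lemma 3.2.** *Let $y$ be reduced for $M$ and let $f\in P_M$. The kernel of $yfd_M$ is $f(X,Y)\kappa(X,Y)$ in position $M$. It vanishes in every other position $M'$ with $l(M')\ge l(M)$.*

*Proof.* There is exactly one straight path for each $(X,Y)$ in position $M$, and it gives the stated term. Every path makes $l(M)$ records, counted with multiplicity.

A path which is not straight has a crossing with input $(Z_1,Z_2)$ and output $(Z_2',Z_1')$, where $|Z_2'|=|Z_2|$ and $Z'_2\neq Z_2$. Choose $a\in Z_1\cap Z_2'$ and $b\in Z_2\cap Z_1'$. The pair $(a,b)$ is recorded, and $a$ still precedes $b$ after the crossing. So this pair is either recorded again or is not an inversion. The ends of the path therefore have fewer than $l(M)$ inversions. ∎

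Lemmas 3.1 and 3.2 give, by induction on $l(M)$:

**Proposition 3.3.** *The map*
$$\bigoplus_{M\in \mathrm{Mat}(\mu,\nu)}P_M\to\mathcal T(\mu,\nu),\qquad (f_M)\mapsto\sum y_Mf_Md_M,$$
*is bijective. This remains true for any other choice of reduced $y_M$. For $g\in P_\nu$, viewed in $P_M$ through the columns of $M$, we have*
$$g\,y_Mfd_M\in y_M\,gf\,d_M+\sum_{l(M')<l(M)}y_{M'}P_{M'}d_{M'}.\tag{3.1}$$

In particular $\mathcal T$ commutes with base change to any integral domain.

Let $\mathcal T_\mu$ be the tensor product, over the parts $\mu_i$ of $\mu$, of the full subcategories of $\mathcal T$ on the compositions of $\mu_i$. Its objects are the refinements of $\mu$.

**Corollary 3.4.** *If $\mu'$ refines $\mu$, composition with the $y_M$ gives a bijection*
$$\bigoplus_{M\in\mathrm{Mat}(\mu,\nu)}\mathcal T_\mu(\mu',\mathrm{row}(M))\xrightarrow{\ \sim\ }\mathcal T(\mu',\nu).$$

*Proof.* A matrix $M'\in\mathrm{Mat}(\mu',\nu)$ amounts to a matrix $M\in \mathrm{Mat}(\mu,\nu)$ together with, for each $i$, a matrix $M^{(i)}$ subdividing the $i$-th row of $M$. The diagram $y_M\circ\bigotimes_iy_{M^{(i)}}$ is reduced for $M'$. Indeed its right factor records the inversions inside a block of $\mu$, and $y_M$ records the others. Apply Proposition 3.3 to both sides. ∎

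### 3.4. The algebra $S_n(F)$

Let $\mathcal S$ be the quotient of $\mathcal T$ by the two-sided ideal generated by the multiplications by elements of the $I_\mu$. It is a monoidal category. Put
$$S_n(F)=\bigoplus_{\mu,\nu}\mathcal S(\mu,\nu),$$
where $\mu$ and $\nu$ run over the compositions of $n$. This is an $A_n$-algebra, and it commutes with base change to any integral domain. Proposition 3.3 gives surjections
$$\bigoplus_{M\in\mathrm{Mat}(\mu,\nu)}A_M\longrightarrow\mathcal S(\mu,\nu).\tag{3.2}$$

## 4. Periodic points

*In this section, until Theorem A, $R$ is an algebraically closed field, of any characteristic.*

### 4.1. Cycles

A point of $\Lambda_n$ is a multiset $s$ of $n$ elements of $R$. It is a point of $A_n$ when it is *stable*, that is, when $F(s)=s$. In that case $s=\sum_cs_c\,c$, where $c$ runs over the cycles of $F$. The *multiplier* of a cycle $c$ is
$$\lambda_c=\prod_{z\in c}F'(z).$$
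We call $c$ *good* if $\lambda_c$ is neither zero nor a root of unity. A stable multiset is good if its cycles are.

**Lemma 4.1.** *The algebra $A_n$ is reduced at every good stable multiset $s$.*

*Proof.* For $z$ in the support of $s$, let $u_z$ be the family of local coordinates $x_i-z$ of the variables near $z$. The completion of $\Lambda_n$ at $s$ is the power series ring in the $\sigma_j(u_z)$. The ideal $I_n$ contains the elements
$$F^*\sigma_j(u_{F(z)})-\sigma_j(u_{F(z)})=F'(z)^j\sigma_j(u_z)-\sigma_j(u_{F(z)})+(\text{terms of degree}>j).$$
Fix $j$ and let $z$ run over a cycle $c$. The leading forms have determinant $\pm(\lambda_c^j-1)\ne0$ in the $\sigma_j(u_z)$. So these elements generate the maximal ideal. ∎

### 4.2. A trace formula

For stable multisets $s'$ and $s''$, define a product of Gaussian binomial coefficients:
$$\beta(s',s'')=\prod_c\binom{s'_c+s''_c}{s'_c}_{\lambda_c}.$$
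The next statement is an algebraic Lefschetz formula.

**Proposition 4.2.** *Let $s$ be a stable multiset of size $a+b$ and let $f\in P_{(a,b)}$. Then*
$$m_{a,b}(f)(s)=\sum\beta(s',s'')f(s',s''),$$
*where the sum is over the decompositions $s=s'+s''$ into stable multisets of sizes $a$ and $b$.*

*Proof.* Put $\Delta=\prod_{i\le a<j}(x_i-x_j)$ and $\partial(g)=\sum_{X\in\Pi(a,b)}g(X)/\Delta(X)$. Write $\Delta=\sum_\alpha u_\alpha v_\alpha$, with $u_\alpha$ symmetric in the first $a$ variables and $v_\alpha$ symmetric in the last $b$. The sum $\sum_\alpha u_\alpha(X')v_\alpha(X)$ vanishes unless $X'=X$. Hence
$$g=\sum_\alpha\partial(gu_\alpha)v_\alpha\qquad\text{for all } g\in P_{(a,b)}.$$

Let $D$ be the fibre at $s$ of the $\Lambda_{a+b}$-algebra $P_{(a,b)}$. Since $s$ is stable, $F^*$ acts on $D$. The preceding identity gives
$$\operatorname{Tr}(fF^*\mid D)=\sum_\alpha\partial\big(f\,F^*(v_\alpha)\,u_\alpha\big)(s)=m_{a,b}(f)(s).$$

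The local factors of $D$ are indexed by all the decompositions $s=s'+s''$ of sizes $(a,b)$. They are permuted by $F^*$, so only the stable decompositions contribute to the trace. On such a factor, $F^*$ preserves the powers of the maximal ideal. We may therefore replace $f$ by its value $f(s',s'')$.

In the coordinates of Lemma 4.1, this factor is $\bigotimes_zD_z$. For $z\in c$, the algebra $D_z$ is the quotient of $\Lambda_{s'_c}\otimes\Lambda_{s''_c}$ by the symmetric polynomials of positive degree. It is graded, and its Hilbert polynomial is the Gaussian binomial coefficient. Up to terms of higher degree, $F^*$ sends $D_{F(z)}$ to $D_z$ and multiplies degree $j$ by $F'(z)^j$. Its trace is thus $\beta(s',s'')$. ∎

### 4.3. Induced modules

A good stable multiset $s$ of size $n$ defines a primitive idempotent of $A_n$. Let $\langle s\rangle$ be the corresponding object of the idempotent completion of $\mathcal S$. For a sequence $\mathbf s=(s_1,\dots,s_r)$, put $\langle\mathbf s\rangle=\langle s_1\rangle\otimes\dots\otimes\langle s_r\rangle$. A sequence of cycles is called a *word*.

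Merges and splits commute with symmetric polynomials. Their only components are therefore maps
$$m_{s,s'}:\langle s,s'\rangle\to\langle s+s'\rangle,\qquad d_{s,s'}:\langle s+s'\rangle\to\langle s,s'\rangle .$$
By Proposition 4.2, $m_{s,s'}d_{s,s'}=\beta(s,s')$.

By (3.1), (3.2) and Lemma 4.1, the space $\operatorname{Hom}(\langle\mathbf s\rangle,\langle\mathbf s'\rangle)$ is spanned by one diagram for each matrix of stable multisets with row sums $\mathbf s$ and column sums $\mathbf s'$. If $n(\mathbf s,\mathbf s')$ is the number of these matrices, then
$$\dim\operatorname{Hom}(\langle\mathbf s\rangle,\langle\mathbf s'\rangle)\le n(\mathbf s,\mathbf s').\tag{4.1}$$

**Proposition 4.3.** *Equality holds in (4.1) when $\mathbf s$ is a word.*

*Proof.* Let $c$ be a cycle of length $\delta$. By Proposition 3.3, an endomorphism of $(\delta)$ in $\mathcal T$ which factors through another composition is multiplication by some $m_{a,b}(f)$ with $a,b>0$. It vanishes at $c$ by Proposition 4.2. So there is a one-dimensional $\mathcal T$-module $L_c$, supported on the object $(\delta)$, on which $\Lambda_\delta$ acts by evaluation at $c$.

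Let $\mathbf s=(c_1,\dots,c_r)$ and $\mu=(|c_1|,\dots,|c_r|)$. Put
$$N=\mathcal T\otimes_{\mathcal T_\mu}(L_{c_1}\boxtimes\dots\boxtimes L_{c_r}),$$
and let $v$ be its generator. By Corollary 3.4, $N(\nu)$ has a basis formed by the $y_Mv$, where $M\in\mathrm{Mat}(\mu,\nu)$ has a single non-zero entry in each row. By (3.1), $P_\nu$ acts triangularly, and its generalised weights are sequences of stable multisets.

It suffices to prove that $I_\nu$ kills $N(\nu)$ for every $\nu$. Then $N$ is a quotient of $\operatorname{Hom}(\langle\mathbf s\rangle,-)$, and $\dim N(\nu)$ is the sum of the bounds (4.1) over the $\mathbf s'$ of sizes $\nu$.

Call a vector of $N(\mu')$ *pure* if it is an eigenvector of $P_{\mu'}$ whose weight is a word. Every split kills a pure vector, since a cycle is not a sum of two non-empty stable multisets. A non-zero pure vector therefore spans a $\mathcal T_{\mu'}$-module isomorphic to a product of modules $L_c$.

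We claim that a crossing sends a pure vector to a sum of pure vectors. By the universal property of induction, it is enough to check this for $r=2$ and the vector $v$.

- If $c_1\ne c_2$, the generalised weights have multiplicity one, and the claim follows.
- If $c_1=c_2=c$, then $N(\mu)$ has basis $v,\ dmv$. Let $g\in P_\mu$ vanish at $(c,c)$. By (3.1), $g\,dmv=\alpha v$ for a scalar $\alpha$. Apply $m$. Proposition 4.2 gives
$$\alpha\,mv=m(g)(2c)\,mv=(1+\lambda_c)\,g(c,c)\,mv=0.$$
Since $mv$ is a basis vector, $\alpha=0$. So $dmv$ is pure.

It follows that each $y_Mv$ is obtained by applying merges to a sum of pure vectors. The elements of $I_\nu$ commute with these merges and kill pure vectors. ∎

### 4.4. Semisimplicity and flatness

Hecke systems are defined in the appendix.

**Proposition 4.4.** *The objects $\langle s\rangle$, with the maps $m_{s,s'}$ and $d_{s,s'}$, form a Hecke system. Its colours are the good cycles and its parameters are their multipliers.*

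*Proof.* By Proposition 4.3, $\langle s\rangle\neq0$. The rest of (H1) has already been seen.

If $s$ and $s'$ have disjoint supports, then $d_{s,s'}m_{s,s'}$ is a non-zero idempotent in an algebra of dimension at most one. This gives (H2).

The morphisms between words are spanned by products of crossings. By (H2), the components of a crossing are combinations of the identity and of the operator $T$ of the appendix. With Proposition 4.3 this gives (H4).

For (H3), let $c$ have length $\delta$. Consider the following endomorphisms of $(2\delta,\delta)$ in $\mathcal T$:
$$y=(m_{\delta,\delta}\otimes1)(1\otimes d_{\delta,\delta}m_{\delta,\delta})(d_{\delta,\delta}\otimes1),\qquad y'=d_{2\delta,\delta}\,m_{2\delta,\delta}.$$
The first is $y_Md_M$ for $M=\left(\begin{smallmatrix}\delta&\delta\\ \delta&0\end{smallmatrix}\right)$, which is the unique position of maximal length. In this position both kernels equal $\kappa(X,Y)$. So the expansion of $y-y'$ in Proposition 3.3 involves only matrices $M'$ with $M'_{12}<\delta$.

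The terms with $0<M'_{12}<\delta$ vanish on $\langle2c,c\rangle$. Hence $y-y'$ is a scalar on this object. Composing with $d_{2c,c}$ shows that the scalar is
$$(1+\lambda_c)^2-(1+\lambda_c+\lambda_c^2)=\lambda_c .$$

On $\langle c,c,c\rangle$, let $E_i=T_i+1$ be $dm$ in positions $i,i+1$. We have shown that $E_1E_2E_1-\lambda_cE_1$ is the triple merge followed by the triple split. The same argument for $(\delta,2\delta)$ gives the same value for $E_2E_1E_2-\lambda_cE_2$. Since $E_i^2=(1+\lambda_c)E_i$, the equality of these two elements is the braid relation for $T_1$ and $T_2$. ∎

We now return to an arbitrary integral domain.

**Theorem A.** *Let $R$ be an integral domain, $\Omega$ an algebraic closure of its field of fractions, and $F\in R[x]$ a monic polynomial of degree at least $2$. Suppose that all cycles of $F$ in $\Omega$ are good. Then $S_n(F)$ is a free $R$-module of finite rank, and $S_n(F)\otimes_R\Omega$ is semisimple.*

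*Proof.* Proposition 4.4 and Lemma 7.1 give semisimplicity, and equality in (4.1) for all sequences. The algebras $A_M\otimes\Omega$ are reduced, so (3.2) is bijective over $\Omega$. Its source is free over $R$ by Lemma 2.2. Hence the surjection (3.2) is also injective over $R$. ∎

## 5. Gelfand–Graev modules

From now on, $q$ is a power of a prime $p$, and $k$ is an algebraically closed field of characteristic $\ell\notin\{0,p\}$. Put $G_n=\mathrm{GL}_n(q)$. Let $\mathcal O$ be a complete discrete valuation ring of characteristic zero with residue field $k$, containing the roots of unity of order $p|G_n|$. Let $K$ be an algebraic closure of its field of fractions.

### 5.1. Notation and known results

In this section $F=x^q$ and $R=\mathcal O$. Fix an embedding $\overline{\mathbf F}_q^\times\to K^\times$. It identifies the semisimple classes of $G_n$ with the stable multisets of $n$ non-zero elements of $K$. A non-zero cycle $c$ has multiplier $\lambda_c=q^{|c|}$, so it is good.

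In $A_n$ we have $\sigma_n^q=\sigma_n$, so $\sigma_n^{q-1}$ is an idempotent. It cuts out direct factors $A_\mu^\circ$ of $A_\mu$ and $S_n^\circ$ of $S_n(x^q)$. By Lemmas 2.2 and 4.1, $A_n^\circ$ is the ring of functions on these multisets which are given by elements of $\Lambda_n$.

Let $Q_\mu=L_\mu U_\mu$ be the upper block triangular subgroup of type $\mu$, and let $e_\mu$ be the averaging idempotent of $U_\mu$. Fix a non-trivial character $\psi:\mathbf F_q\to\mathcal O^\times$. Let $\eta_\mu$ be the idempotent of the lower unitriangular subgroup of $L_\mu$ attached to the character $u\mapsto\psi(\sum u_{i+1,i})$. Put
$$\varepsilon_\mu=e_\mu\eta_\mu,\qquad\Gamma_\mu=\mathcal OG_n\,\varepsilon_\mu .$$
Thus $\Gamma_n$ is the Gelfand–Graev module, and $\Gamma_\mu=\Gamma_{\mu_1}\circ\dots\circ\Gamma_{\mu_r}$, where $\circ$ is Harish-Chandra induction. We use the following results.

**(a)** The module $\bigoplus_\mu\Gamma_\mu$ is a progenerator of $\mathcal OG_n$ ([V, Chapter III], [Bo]).

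**(b)** The map $\mathcal OL_\mu\eta_\mu\to e_\mu\Gamma_n$, $x\mapsto xe_\mu\eta_n$, is an isomorphism. This is Rodier's theorem [DM, Chapter 14], in its form over $\mathcal O$ (see [Bo]). Only the open double coset contributes to $e_\mu\Gamma_n$.

**(c)** We have $K\Gamma_n=\bigoplus_s\pi_s$, where $\pi_s$ is the generic irreducible representation in the Lusztig series of $s$ ([G], [DM, Chapters 13–15]). Moreover:

- $\pi_c$ is cuspidal when $c$ is a cycle;
- $\pi_s\circ\pi_{s'}$ lies in the series of $s+s'$, and it is irreducible when $s$ and $s'$ have disjoint supports;
- the degrees are given by
$$\frac{\dim\pi_s}{|G_n|}=q^{-\binom n2}\prod_c\frac{\lambda_c^{\binom{s_c}2}}{(\lambda_c-1)\cdots(\lambda_c^{s_c}-1)} .$$

**(d)** Inside the ring $\operatorname{End}(K\Gamma_n)$ of functions of $s$, we have $\operatorname{End}(\Gamma_n)=A^\circ_n$ ([He], [LS]). In [LS] this ring is described as the span of the Brauer characters of the dual group in characteristic $p$, after inverting $p$ and the bad primes. For $\mathrm{GL}_n$ there is no bad prime, and the exterior powers generate the ring of Brauer characters.

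**(e)** Let $w$ be the permutation matrix which exchanges two blocks, with $wL_{(b,a)}w^{-1}=L_{(a,b)}$. The map
$$\theta_{a,b}:\Gamma_{(a,b)}\to\Gamma_{(b,a)},\qquad \varepsilon_{(a,b)}\mapsto e_{(a,b)}\,w\,\varepsilon_{(b,a)},$$
is an isomorphism [HL]. It commutes with the endomorphisms of $\Gamma_a$ and $\Gamma_b$.

**(f)** For each cycle $c$ there is $T\in\operatorname{End}(\pi_c\circ\pi_c)$ with $(T-\lambda_c)(T+1)=0$. Its copies in adjacent positions identify $\operatorname{End}(\pi_c^{\circ r})$ with the Hecke algebra of $\mathfrak S_r$ with parameter $\lambda_c$ (see [BDK, §2.5]).

### 5.2. Generators

By (d), the ring $A_\mu^\circ$ acts on $\Gamma_\mu$. Let $\mu=(a,b)$ and $n=a+b$. Define
$$m:\Gamma_\mu\to\Gamma_n,\quad\varepsilon_\mu\mapsto e_\mu\eta_n,\qquad\qquad d^0:\Gamma_n\to\Gamma_\mu,\quad\eta_n\mapsto\eta_ne_\mu .$$
These maps are associative and coassociative. Indeed, for $\nu$ with three parts, both iterated composites are given by $e_\nu\eta_n$ in the first case and by $\eta_ne_\nu$ in the second.

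By (b), $m$ is a basis of the $A^\circ_\mu$-module $\operatorname{Hom}(\Gamma_\mu,\Gamma_n)$. A lower unitriangular matrix which lies in $Q_\mu$ lies in $L_\mu$. Therefore
$$\text{the part of } e_\mu\eta_ne_\mu \text{ supported on } Q_\mu \text{ is } q^{-ab}\varepsilon_\mu.\tag{5.1}$$

**Proposition 5.1.** *The algebra $\operatorname{End}(\bigoplus_\mu\Gamma_\mu)$ is generated by the $A_\mu^\circ$ and by the maps $m$ and $d^0$ applied to adjacent factors.*

*Proof.* We have $\operatorname{Hom}(\Gamma_\mu,\Gamma_\nu)=\varepsilon_\mu\mathcal OG_n\varepsilon_\nu$. This is the direct sum of its parts supported on the double cosets $Q_\mu xQ_\nu$, which are indexed by $M\in \mathrm{Mat}(\mu,\nu)$. Take for $x$ the permutation of minimal length. Then $e_\mu xe_\nu=e_{\mathrm{row}(M)}\,x\,e_{\mathrm{col}(M)}$. By (b) and its right-handed version, the part indexed by $M$ is
$$\eta_\mu\,\mathcal OL_\mu\, e_{\mathrm{row}(M)}\,x\,e_{\mathrm{col}(M)}\,\mathcal OL_\nu\,\eta_\nu=\eta_\mu\, e_{\mathrm{row}(M)}\,A^\circ_M\,x\,e_{\mathrm{col}(M)}\,\eta_\nu .$$
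Its elements are composites of splits, an element of $A_M^\circ$, the intertwining operator attached to $x$, and merges. That operator is a product of maps $\theta_{a,b}$, along a minimal sequence of exchanges of blocks. It remains to show that the $\theta_{a,b}$ are obtained from the stated generators. We use induction on $a+b$.

Decompose $d^0_{b,a}m_{a,b}$ along the double cosets:
$$d^0_{b,a}m_{a,b}=\theta_{a,b}\,\gamma+\varphi,\qquad\gamma\in A^\circ_{(a,b)} .$$
Here $\varphi$ is supported outside $Q_{(a,b)}wQ_{(b,a)}$, and it involves only maps $\theta_{a',b'}$ with $a'+b'<a+b$. So it suffices to show that $\gamma$ is a unit.

Compose on the right with $\theta_{b,a}$, and take the part supported on $Q_{(b,a)}$. This part is an element of $A^\circ_{(b,a)}$.

- The term $\varphi\,\theta_{b,a}$ contributes $0$, because of its support.
- The term $\theta_{a,b}\gamma\,\theta_{b,a}$ contributes a multiple of $\gamma$.
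- By (e), $m_{a,b}\theta_{b,a}$ is a basis of $\operatorname{Hom}(\Gamma_{(b,a)},\Gamma_n)$, so it is $m_{b,a}$ times a unit. By (5.1), the left side contributes a unit.

Hence $\gamma$ is a unit. ∎

### 5.3. Normalisation

By (c), the only components of $m$ and $d^0$ over $K$ are maps $m_{s,s'}$ and $d^0_{s,s'}$ between $\pi_s\circ\pi_{s'}$ and $\pi_{s+s'}$.

Let $\tau$ denote the coefficient of the identity in a group algebra. For $\mu=(a,b)$ and $f\in\eta_\mu KL_\mu\eta_\mu$, the endomorphism $mfd^0$ of $K\Gamma_n$ is given by the element $\eta_ne_\mu f\eta_n$, and
$$\tau(\eta_ne_\mu f\eta_n)=\tau(e_\mu f\eta_n)=q^{-2ab}\,\tau(f).$$
The value of $\tau$ on the idempotent of $\eta_nKG_n\eta_n$ attached to $s$ is $\dim\pi_s/|G_n|$. Take for $f$ the idempotent attached to $(s,s')$. The degree formula in (c) gives
$$m_{s,s'}\,d^0_{s,s'}=q^{-ab}\,\beta(s,s')\prod_c\lambda_c^{-s_cs'_c}.$$

Consider the polynomial
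$$u=q^{ab}\prod_{i\le a<j}\frac{x_i^q-x_j^q}{x_i-x_j}\in P_{(a,b)} .$$
The map $x\mapsto x^q$ permutes the pairs of distinct points of $s\times s'$, so their factors multiply to $1$. The pairs of equal points give derivatives. Hence
$$u(s,s')=q^{ab}\prod_c\lambda_c^{s_cs'_c}.$$
These values are powers of $q$, so $u$ is a unit of the finite $\mathcal O$-algebra $A^\circ_{(a,b)}$. They are multiplicative in $s$ and in $s'$. The maps $d=ud^0$ are therefore coassociative, and
$$m_{s,s'}\,d_{s,s'}=\beta(s,s').\tag{5.2}$$

### 5.4. Morita equivalence

**Theorem B.** *There is an isomorphism of $\mathcal O$-algebras*
$$S_n^\circ\xrightarrow{\ \sim\ }\operatorname{End}_{\mathcal OG_n}\Big(\bigoplus_\mu\Gamma_\mu\Big)$$
*which preserves the multiplications, the merges $m$ and the splits $d$. In particular $\mathcal OG_n$ is Morita equivalent to $(S_n^\circ)^{\mathrm{op}}$.*

*Proof.* We first check that the $\pi_s$ form a Hecke system. Axioms (H1) and (H2) follow from (c) and (5.2).

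The element $d_{c,c}m_{c,c}/(1+\lambda_c)$ is an idempotent, different from $0$ and $1$, of the two-dimensional algebra $\operatorname{End}(\pi_c\circ\pi_c)$. With $T$ as in (f), the element $d_{c,c}m_{c,c}-1$ is therefore $T$ or $-\lambda_cT^{-1}$. In both cases its copies satisfy the braid relation and generate the Hecke algebra. This gives (H3).

By (H2), every word is isomorphic, through the operators $T$ of the appendix, to one in which equal letters are adjacent. For such words, (H4) follows from (f) and the Mackey formula.

Proposition 4.4 and Lemma 7.1 now give an isomorphism over $K$ which preserves merges and splits. It also preserves the multiplications, since these act by the same scalars on the summands $\langle\mathbf s\rangle$.

The $\mathcal O$-module $S_n^\circ$ is free. Indeed, by Lemma 6.1 below, $x^q$ is a specialisation of a polynomial over $\mathcal O[t]$ to which Theorem A applies. So $S_n^\circ$ embeds in $K\otimes S_n^\circ$. Its image is the subalgebra generated by the multiplications, merges and splits. By Proposition 5.1, this is the whole endomorphism algebra over $\mathcal O$. ∎

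## 6. Deformation

### 6.1. A family of polynomials

Let $h$ be a divisor of $q-1$ prime to $\ell$, and let $C\subset\mathcal O^\times$ be the group of $h$-th roots of unity. Choose a $C$-stable subset $\{\rho_1,\dots,\rho_q\}$ of $\mathcal O$ whose elements have distinct images in $k$. For instance, take $0$ and $(q-1)/h$ orbits of units, which is possible because $k$ is infinite. Put
$$F_t(x)=\prod_{i=1}^q(x-t\rho_i)\in\mathcal O[t][x].$$
Then $F_0=x^q$, and $F_t(\zeta x)=\zeta F_t(x)$ for $\zeta\in C$.

**Lemma 6.1.** *All cycles of $F_t$ are good, over an algebraic closure of $K(t)$ and over an algebraic closure of $k(t)$.*

*Proof.* Take a non-archimedean absolute value which is trivial on the constants and satisfies $|t|>1$. The substitution $x=ty$ conjugates $F_t$ to $t^{q-1}Q(y)$, where $Q=\prod(y-\rho_i)$. It does not change the multipliers.

If $|y|>1$, the orbit of $y$ is unbounded. If $y$ is periodic, we therefore have $|y|\le1$ and $|t^{q-1}Q(y)|\le1$. So $|Q(y)|<1$, and $y$ reduces to a root of $Q$. This root is simple, so $|Q'(y)|=1$.

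A cycle of length $\delta$ thus has a multiplier of absolute value $|t|^{(q-1)\delta}>1$. ∎

### 6.2. The Donald–Flanigan problem

**Theorem C.** *Let $k$ be an algebraically closed field of characteristic $\ell>0$, with $\ell\nmid q$. Let $H$ be a group with $\mathrm{SL}_n(q)\subset H\subset\mathrm{GL}_n(q)$ whose index in $\mathrm{GL}_n(q)$ is prime to $\ell$. Then there is a $k[[t]]$-algebra $B$, free of rank $|H|$, such that*
$$B/tB\simeq kH\qquad\text{and}\qquad B\otimes_{k[[t]]}\overline{k((t))}\simeq\prod_{\chi\in\operatorname{Irr}(H)}\mathrm{M}_{\chi(1)}\big(\overline{k((t))}\big).$$

*Proof.* Let $h=[G_n:H]$, and take $C$ and $F_t$ as in §6.1.

The characters $\chi$ of $G_n/H$ act on $\mathcal OG_n$ by $g\mapsto\chi(g)g$. They fix the $\varepsilon_\mu$ and the maps $m$ and $d^0$. On the parameters $s$, they act by multiplication by the $h$-th roots of unity, and this identifies their group with $C$. The function $u$ of §5.3 is invariant, so they also fix $d$.

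On the other side, $C$ acts on $S_n(F_t)$ through $x_i\mapsto\zeta x_i$. This action fixes the merges and splits, because the $\kappa_{ab}$ are invariant. The isomorphism of Theorem B is therefore $C$-equivariant.

Let $e$ be the averaging idempotent of $C$ in $\mathcal OG_n\rtimes C$. Its conjugates under $G_n$ are the primitive idempotents of $\mathcal OC$, so it generates the unit ideal. Moreover $e(\mathcal OG_n\rtimes C)e\simeq\mathcal OH$. The $\varepsilon_\mu$ also generate the unit ideal, by (a). Hence $\mathcal OH$ is Morita equivalent to $(S_n^\circ\rtimes C)^{\mathrm{op}}$.

Put $\mathcal R=\mathcal O[[t]]$. By Theorem A and Lemma 6.1, $S_n(F_t)$ is free over $\mathcal O[t]$. Extend scalars to $\mathcal R$. The idempotent $\sigma_n^{q-1}$ of $A_n(x^q)$ has a unique lift $\epsilon\in A_n(F_t)\otimes\mathcal R$. It is $C$-invariant by uniqueness, and its image in $S_n(F_t)\otimes\mathcal R$ is central. The algebra
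$$D=\big(\epsilon\,(S_n(F_t)\otimes\mathcal R)\rtimes C\big)^{\mathrm{op}}$$
is free over $\mathcal R$, and $D/tD$ is Morita equivalent to $\mathcal OH$.

Write $\mathcal OH\simeq f\,\mathrm M_r(D/tD)\,f$ for an idempotent $f$, and lift $f$ to an idempotent $\tilde f\in\mathrm M_r(D)$. The algebra
$$\mathcal B=\tilde f\,\mathrm M_r(D)\,\tilde f$$
is free over $\mathcal R$, and $\mathcal B/t\mathcal B\simeq\mathcal OH$. Put $B=\mathcal B\otimes_{\mathcal R}k[[t]]$. Then $B/tB\simeq kH$.

By Theorem A and Lemma 6.1, applied now over $k[t]$, the algebra $S_n(F_t)\otimes\overline{k((t))}$ is semisimple. Semisimplicity passes to the skew group algebra, since $\ell\nmid h$. It also passes to matrix algebras and to truncations by idempotents. So $B\otimes\overline{k((t))}$ is semisimple.

It remains to find the sizes of its factors. The set of points of $\operatorname{Spec}\mathcal R$ where the fibre of $\mathcal B$ is separable is open, and hence connected. Over this set, $\mathcal B$ is an Azumaya algebra over a finite étale centre. The sizes of the matrix factors of its geometric fibres are therefore constant. The set contains the generic point of $\operatorname{Spec}k[[t]]$. It also contains the prime $(t)$, where the geometric fibre is $KH$. ∎

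Central idempotents lift along such a deformation, so every block of $kH$ has a separable deformation. If $Z$ is a central $\ell'$-subgroup of $H$, then $k[H/Z]$ is a sum of blocks of $kH$. We obtain:

**Corollary 6.2.** *The Donald–Flanigan conjecture holds for $\mathrm{GL}_n(q)$ in every characteristic not dividing $q$. It holds for $\mathrm{SL}_n(q)$, $\mathrm{PGL}_n(q)$ and $\mathrm{PSL}_n(q)$ in every characteristic not dividing $q(q-1)$.*

**Remark 6.3.** The lifting of $f$ in the proof shows that having a separable deformation is a Morita invariant. Let $G$ be a finite reductive group in characteristic $p$, and let $s$ be a semisimple $\ell'$-element of the dual group whose centraliser is a Levi subgroup. Let $L\subset G$ be the dual Levi subgroup. By [BR, §11], the sum of the blocks of $kG$ attached to $s$ is Morita equivalent to the sum of the unipotent blocks of $kL$. These blocks therefore have separable deformations whenever $L$ is a product of finite general linear groups.

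## 7. Appendix: a uniqueness lemma

Fix a field, a set of *colours*, and for each colour $c$ a scalar $\lambda_c$ which is neither zero nor a root of unity. Let $s,s'$ run over the non-empty finite multisets of colours, and define $\beta(s,s')$ as in §4.2.

Consider objects $\langle s\rangle$ of a linear monoidal category, with morphisms
$$m_{s,s'}:\langle s\rangle\otimes\langle s'\rangle\to\langle s+s'\rangle,\qquad d_{s,s'}:\langle s+s'\rangle\to\langle s\rangle\otimes\langle s'\rangle .$$
We use the notation $\langle \mathbf s\rangle$ and $n(\mathbf s,\mathbf s')$ of §4.3. A word is a sequence of colours. Define $T:\langle c,c'\rangle\to\langle c',c\rangle$ by
$$T=d_{c',c}\,m_{c,c'}\ \text{ if } c\neq c',\qquad T=d_{c,c}\,m_{c,c}-1\ \text{ if } c=c'.$$
On a word, $T_i$ denotes $T$ in positions $i,i+1$. We call these data a *Hecke system* if the following hold.

- **(H1)** The objects $\langle s\rangle$ are non-zero, $m$ is associative, $d$ is coassociative, and $m_{s,s'}d_{s,s'}=\beta(s,s')$.
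- **(H2)** If $s$ and $s'$ have disjoint supports, then $d_{s,s'}m_{s,s'}=1$.
- **(H3)** We have $T_1T_2T_1=T_2T_1T_2$ on $\langle c,c,c\rangle$.
- **(H4)** The space of morphisms between two words is spanned by products of the $T_i$. Its dimension is the number of colour-preserving bijections between the two words.

**Lemma 7.1.** *Given two Hecke systems with the same parameters, there are linear isomorphisms between their spaces $\operatorname{Hom}(\langle\mathbf s\rangle,\langle\mathbf s'\rangle)$ which preserve composition, and which preserve the maps $m$ and $d$ in all positions. These spaces have dimension $n(\mathbf s,\mathbf s')$. The endomorphism algebra of any finite sum of objects $\langle\mathbf s\rangle$ is semisimple.*

*Proof.* By (H1) and (H2), we have $T^2=1$ on distinct colours, and $(T-\lambda_c)(T+1)=0$ on $\langle c,c\rangle$.

For a word $\mathbf c$ with sum $s$, let $d_{\mathbf c}:\langle s\rangle\to\langle\mathbf c\rangle$ and $m_{\mathbf c}:\langle\mathbf c\rangle\to\langle s\rangle$ be the iterated maps. Then
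$$m_{\mathbf c}d_{\mathbf c}=[s]!:=\prod_c[s_c]_{\lambda_c}!\neq0 .$$
If $c_i=c_{i+1}$, then $T_id_{\mathbf c}=\lambda_{c_i}d_{\mathbf c}$. Otherwise $T_id_{\mathbf c}=d_{\mathbf c'}$ and $m_{\mathbf c'}T_i=m_{\mathbf c}$, where $\mathbf c'$ is obtained by exchanging the two letters.

We check the braid relation on words of three letters which are not all equal.

- If the letters are distinct, both sides have the same composite with the isomorphism $d_{\mathbf c}$.
- On $\langle c,c,c'\rangle$ with $c\ne c'$, axiom (H2) gives $T_1+1=d_{(c,c,c')}m_{(c,c,c')}$, and similarly for $T_2+1$ on $\langle c',c,c\rangle$. Hence
$$T_1T_2(T_1+1)=d_{(c',c,c)}\,m_{(c,c,c')}=(T_2+1)T_1T_2 .$$
- The two other orderings follow from this one, using $T^2=1$ on distinct colours.

There is thus a well-defined morphism $T_x$ for each colour-preserving bijection $x$ between two words. By (H4) these morphisms form a basis, and their multiplication depends only on the $\lambda_c$.

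Every word is isomorphic to a word $\mathbf c$ in which equal letters are adjacent. Its endomorphism algebra is the tensor product of the Hecke algebras of the groups $\mathfrak S_{s_c}$ with parameters $\lambda_c$, which is semisimple. In this algebra, $y=d_{\mathbf c}m_{\mathbf c}$ is non-zero and satisfies $T_iy=\lambda_{c_i}y$ for each generator $T_i$. It also satisfies $y^2=[s]!\,y$. Hence $y=\sum_xT_x$. It follows that every $d_{\mathbf c'}m_{\mathbf c}$ has an expansion in the $T_x$ which depends only on the parameters.

Choose a word with sum $s$ for each $s$. For a sequence $\mathbf s$, let $d_{\mathbf s}$ and $m_{\mathbf s}$ be the tensor products of the corresponding maps, and put $[\mathbf s]!=\prod_i[s_i]!$. The element $p_{\mathbf s}=d_{\mathbf s}m_{\mathbf s}/[\mathbf s]!$ is the symmetrising idempotent of a Young subgroup. The map
$$\varphi\mapsto d_{\mathbf s'}\,\varphi\,m_{\mathbf s}/[\mathbf s]!$$
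identifies $\operatorname{Hom}(\langle\mathbf s\rangle,\langle\mathbf s'\rangle)$ with the morphisms between words cut out by $p_{\mathbf s}$ and $p_{\mathbf s'}$. It is compatible with composition.

By associativity, this map sends merges and splits to tensor products of elements $d_{\mathbf c'}m_{\mathbf c}$, divided by $[\mathbf s]!$. These depend only on the parameters, which proves the first assertion. Semisimplicity follows from that of the Hecke algebras. The dimension is the number of double cosets of the two Young subgroups, which is $n(\mathbf s,\mathbf s')$. ∎

## References

[BG] N. Barnea, Y. Ginosar, *A separable deformation of the quaternion group algebra*, Proc. Amer. Math. Soc. 136 (2008).

[Bo] C. Bonnafé, *A progenerator for representations of $\mathrm{SL}_n(\mathbf F_q)$ in transverse characteristic*, C. R. Math. Acad. Sci. Paris 349 (2011).

[BR] C. Bonnafé, R. Rouquier, *Catégories dérivées et variétés de Deligne–Lusztig*, Publ. Math. IHÉS 97 (2003).

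[BDK] J. Brundan, R. Dipper, A. Kleshchev, *Quantum linear groups and representations of $\mathrm{GL}_n(\mathbf F_q)$*, Mem. Amer. Math. Soc. 149 (2001).

[CR] J. Chuang, R. Rouquier, *Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification*, Ann. of Math. 167 (2008).

[DM] F. Digne, J. Michel, *Representations of finite groups of Lie type*, Cambridge University Press, 1991.

[DJ] R. Dipper, G. James, *The $q$-Schur algebra*, Proc. London Math. Soc. 59 (1989).

[DF] J. D. Donald, F. J. Flanigan, *A deformation-theoretic version of Maschke's theorem for modular group algebras: the commutative case*, J. Algebra 29 (1974).

[ES] K. Erdmann, M. Schaps, *Deformation of tame blocks and related algebras*, Israel Math. Conf. Proc. 7 (1993).

[E1] A. Eteve, *Free monodromic Hecke categories and their categorical traces*, preprint, 2024.

[E2] A. Eteve, *Generic unipotent representations of finite reductive groups*, arXiv:2611.16014.

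[GGS] M. Gerstenhaber, A. Giaquinto, M. Schaps, *The Donald–Flanigan problem for finite reflection groups*, Lett. Math. Phys. 56 (2001).

[GS1] M. Gerstenhaber, M. Schaps, *The modular version of Maschke's theorem for normal abelian $p$-Sylows*, J. Pure Appl. Algebra 108 (1996).

[GS2] M. Gerstenhaber, M. Schaps, *Hecke algebras, $U_q\mathfrak{sl}_n$, and the Donald–Flanigan conjecture for $S_n$*, Trans. Amer. Math. Soc. 349 (1997).

[GKV] V. Ginzburg, M. Kapranov, E. Vasserot, *Residue construction of Hecke algebras*, Adv. Math. 128 (1997).

[G] J. A. Green, *The characters of the finite general linear groups*, Trans. Amer. Math. Soc. 80 (1955).

[He] D. Helm, *Curtis homomorphisms and the integral Bernstein center for $\mathrm{GL}_n$*, Algebra Number Theory 14 (2020).

[HL] R. Howlett, G. Lehrer, *On Harish-Chandra induction and restriction for modules of Levi subgroups*, J. Algebra 165 (1994).

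[LS] T.-J. Li, J. Shotton, *On endomorphism algebras of Gelfand–Graev representations II*, Bull. London Math. Soc. 55 (2023).

[MS] V. Miemietz, C. Stroppel, *Affine quiver Schur algebras and $p$-adic $\mathrm{GL}_n$*, Selecta Math. 25 (2019).

[Sc] M. Schaps, *A modular version of Maschke's theorem for groups with cyclic $p$-Sylow subgroups*, J. Algebra 163 (1994).

[SW] C. Stroppel, B. Webster, *Quiver Schur algebras and $q$-Fock space*, arXiv:1110.1115.

[T] M. Takeuchi, *The group ring of $\mathrm{GL}_n(q)$ and the $q$-Schur algebra*, J. Math. Soc. Japan 48 (1996).

[V] M.-F. Vignéras, *Représentations $\ell$-modulaires d'un groupe réductif $p$-adique avec $\ell\neq p$*, Progress in Mathematics 137, Birkhäuser, 1996.
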